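\documentclass[11pt]{amsart}
\usepackage{fullpage}
\usepackage{mathtools,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\one}{\mathbf{1}}

\title{Final states and blowup sets of the Burgers-Hilbert equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all first singularities of the Burgers-Hilbert equation in $H^s(\R)$ for $3/2<s<11/2$. A function is the state of a solution at its blowup time if and only if it is such a state for the inviscid Burgers equation. This final state determines the solution, and the correspondence is a homeomorphism. The range is optimal: for $s\geq 11/2$ neither equation has all the final states of the other. As a consequence, the cusp of H\"older exponent $1/3$ is stable in $H^s$ exactly when $s>7/2$. For smooth solutions we prove that the possible blowup sets are precisely the nonempty compact sets of Minkowski dimension zero, and that a jump can form at the first singular time.
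\end{abstract}

\maketitle

\section{Introduction}
We study the Burgers-Hilbert (BH) equation on the real line,
\begin{equation}\label{eq:BH}
u_t+uu_x=H[u],\qquad H[f](x)=\frac1\pi\,\mathrm{p.v.}\int_\R\frac{f(y)}{x-y}\,dy .
\end{equation}
It models the motion of a vorticity front \cite{MW,BH}. It conserves the $L^2$-norm and is locally well posed in $H^s$ for $s>3/2$. Castro, C\'ordoba and Gancedo \cite{CCG} showed that solutions can lose regularity in finite time, and Saut and Wang \cite{SW} proved wave breaking for steep data. Recent breaking criteria are given in \cite{BNR,FN}.

The shape of a singularity was first described by Yang \cite{Y1}. That paper constructs an open set of steep data in $H^5$ whose solutions break at one point, approach the stable self-similar Burgers profile, and end in a cusp of exponent $1/3$. Oh and Pasqualotto \cite{OP} constructed cusps of every exponent $1/(2i+1)$ for a class of equations containing \eqref{eq:BH}. The exponent $1/5$ was also obtained in \cite{Y2}. Self-similar constructions for related equations appear in \cite{SW2,KKS}. These works perturb one chosen profile at one point.

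We ask for the complete list of singularities. If $u$ blows up at time $T$, we call the $L^2$-limit of $u(\cdot,t)$ as $t\to T$ its \emph{final state}. Precise versions of the following theorem are in Section \ref{sec:results}.

\begin{theorem}[Rough statement of the main results]
Let $3/2<s<11/2$. The $H^s$ solutions of the BH equation and of the inviscid Burgers equation have exactly the same final states. Up to time translation, each of them is reached by exactly one BH solution, which depends continuously on it. For every $s\geq 11/2$ the two sets of final states differ. A set is the blowup set of a smooth BH solution if and only if it is nonempty, compact and of Minkowski dimension zero.
\end{theorem}

\begin{remark}[Comparison with earlier results]
The range of $s$ contains the space $H^5$ of \cite{Y1}, and we assume nothing about the size or shape of the data. The shocks of \cite{Y1} correspond to the final states that we call simple cusps. Their stability, known in $H^5$ from \cite{Y1,OP}, holds exactly for $s>7/2$ (Corollary \ref{cor:stable}). The profiles of \cite{OP,Y2}, and the nonsmooth Burgers profiles discussed in \cite{CGM}, can be combined at any finite set of points, subject only to the restriction that the Burgers equation imposes in the same space $H^s$ (Corollary \ref{cor:profile}). Moreover, the whole function $u(\cdot,T)$ can be prescribed, and it may have jumps or be singular on a Cantor set.
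\end{remark}

\begin{remark}[The main difficulty and the sources of the method]
A general singularity has many length scales and no single profile. We therefore estimate the graph of $u$ as a plane curve, which stays regular when its tangent becomes vertical. This is the geometric view of blowup of Alinhac \cite{Al} and Christodoulou \cite{Ch}. The difficulty is that every derivative of the nonlocal term produces an inverse power of a vanishing Jacobian. We write this term as an average of functions $Y\log Y$ with $Y>0$, and use positivity through inequalities of the type of Glaeser \cite{Gl} and Bernis \cite{Be}.

A similar logarithmic nonlinearity arises from the different change of variables of Hunter and Ifrim \cite{HI}. We also use the Riccati equation for the minimal slope as in \cite{CE}, Tao's frequency envelopes as presented in \cite{IT}, and Yomdin's way of counting critical values by polynomial approximation \cite{Yo}. Prescribing singularities by solving backward from the blowup time goes back at least to Merle \cite{Me}. For the Burgers equation, blowup sets are sets of critical values, which were studied by Bates and Norton \cite{BN}.
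\end{remark}

\begin{remark}[What remains open]
For $s\geq11/2$ we do not describe the set of final states exactly, although Theorem \ref{thm:main} applies to all these solutions with a lower index. We also do not decide whether every nonzero solution on the line blows up.
\end{remark}

\subsection{Strategy of the proof}
We invert the map $x\mapsto x-tu(x,t)$ and write the inverse as $\id+w$. Blowup means that $\mu=\inf(1+w')$ reaches zero.

\textbf{Step 1.} While $w$ is bounded in $C^{1,\alpha}$, the linearized equation grows in $L^2$ at a rate at most $C\mu^{-1/(1+\alpha)}$. This is integrable up to the blowup time.

\textbf{Step 2.} The same rate governs each dyadic piece of $w$, except for a forcing term supported where $1+w'$ changes by a large factor at that scale. The forcing is harmless in $H^s$ when $s<11/2$.

\textbf{Step 3.} Every blowup solution has a $C^{1,\alpha}$ bound for some $\alpha>0$. The estimates of Step 2 hold in both time directions, and this gives the correspondence.

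\textbf{Step 4.} At a cubic point we compute the effect of the forcing. It acts like a nonzero multiple of $|a|^5$, which is not locally in $H^{11/2}$.

\textbf{Step 5.} If $1+w'$ vanishes flatly, the forcing is harmless for all $s$, and we obtain smooth solutions with prescribed blowup sets. A counting argument shows that no other sets occur.

\subsection{Paper outline}
Section \ref{sec:shear} introduces the new variables and Section \ref{sec:results} states the results. Sections \ref{sec:L2}, \ref{sec:forcing} and \ref{sec:closure} contain the $L^2$-estimates, the bounds on the forcing terms, and the closure of the estimates. The results are proved in Section \ref{sec:proofs}. The appendices collect standard facts and two lemmas.

We write $B(a,\rho)=[a-\rho,a+\rho]$ and $\|\cdot\|_p$ for the $L^p$-norm. An $H^s$ solution is one that is continuous in time with values in $H^s$. A smooth solution is an $H^s$ solution for every $s$.

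\section{Sheared variables}\label{sec:shear}

\subsection{Final states of the inviscid Burgers equation}
For $s>3/2$ let
\[
\mathcal W^s=\{w\in H^s(\R):\ \min(1+w')=0\}.
\]
If $w_*\in\mathcal W^s$ and $\delta>0$, the solution of $v_t+vv_x=0$ with datum $w_*/\delta$ blows up at time $\delta$, with final state
\begin{equation}\label{eq:final}
u_*=\delta^{-1}(\id-X_*^{-1}),\qquad X_*=\id+w_*.
\end{equation}
The inverse $X_*^{-1}$ is single valued off a countable set. An interval on which $X_*$ is constant gives a jump of $u_*$. We put $J_*=X_*'$.

Let $\Sigma^s_\delta$ be the set of functions \eqref{eq:final}. It is in bijection with $\mathcal W^s$, from which it takes its topology. By well-posedness of the Burgers equation, $\Sigma^s_\delta$ is an open subspace of $\Sigma^s_{\delta'}$ when $\delta'<\delta$. The set of all final states of $H^s$ Burgers solutions is
\[
\Sigma^s=\bigcup_{\delta>0}\Sigma^s_\delta ,
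\]
with the topology in which each $\Sigma^s_\delta$ is an open subspace.

For $s>7/2$, we call $u_*\in\Sigma^s$ a \emph{simple cusp} if $J_*$ has exactly one zero and $J_*''>0$ there. Equivalently, the graph of $u_*$ has exactly one vertical tangent and the contact is cubic. This does not depend on $\delta$.

\subsection{The equation of $w$}
Let $u$ be an $H^s$ solution of \eqref{eq:BH}, $s>3/2$, on an interval $I\subset(0,\infty)$, and suppose that $1-tu_x>0$. Define
\[
A=\id-tu,\qquad X=A^{-1}=\id+w,\qquad J=X_a,\qquad \mu(t)=\inf_aJ(a,t)\in(0,1].
\]
Then $w\in C(I;H^s)$ by Appendix \ref{ap:facts}. Changing variables and using $\int w^2w_a\,da=0$, we get
\begin{equation}\label{eq:dict}
u\circ X=\frac wt,\qquad u_x\circ X=\frac1t\Big(1-\frac1J\Big),\qquad \|w\|_2=t\|u\|_2 .
\end{equation}
Since $A_t+uA_x=-tH[u]$, we have
\begin{equation}\label{eq:w1}
w_t=\frac wt+JV,\qquad V=tH[u]\circ X.
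\end{equation}

Fix an even function $k$, supported in $[-1,1]$ and smooth away from $0$, with $k(x)=\frac1\pi\log|x|$ for $|x|\leq\frac12$ and $\int k=0$. Let $\Psi(x)=\int_0^xk$. Then $\Psi$ is odd, supported in $[-1,1]$, and $|\Psi^{(i)}(x)|\lesssim|x|^{1-i}$ for $i\geq2$. Write $H[u]=k*u_x+E$. The multiplier $u\mapsto E$ has a bounded, rapidly decaying symbol, so
\begin{equation}\label{eq:E}
\|E\|_{H^i}\lesssim_i\|u\|_{H^{-1}}\quad\text{for all }i.
\end{equation}
From $tu_x=1-A_x$ we get $t(k*u_x)(x)=-\int k(x-X(b))\,db$. With $Y_h(a)=X(a+h)-X(a)$, this gives
\begin{equation}\label{eq:w}
V=-\int k(Y_h)\,dh+tE(X),\qquad
w_t=\frac wt+\partial_a\int\Psi(Y_h)\,dh+tJE(X).
\end{equation}

\subsection{Controlled solutions and Lagrangian trajectories}
Let $M\geq1$ and $0<\alpha\leq1$. We say that $u$ is \emph{$(M,\alpha)$-controlled} on $I$ if $I\subset[M^{-1},M]$ and
\[
1-tu_x>0,\qquad \|w\|_2+\|w\|_{C^{1,\alpha}}\leq M\qquad\text{on }I.
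\]
For such solutions we put $\gamma=\alpha/(1+\alpha)$ and $\tau=\sup I-t$. Implicit constants may depend on $M$, $\alpha$ and $s$, but not on $\mu$. The integrands in \eqref{eq:w} vanish for $|h|\geq h_0:=1+2M$. By \eqref{eq:w1} and a change of variables,
\begin{equation}\label{eq:wt}
\|w_t\|_2\lesssim1 .
\end{equation}

\begin{lemma}\label{lem:kernel}
For a controlled solution, $|\partial_aY_h|/|Y_h|\leq\Lambda_h:=C(\mu|h|)^{\gamma-1}$. Consequently
\[
\int_{|h|\leq h_0}\Lambda_h\,dh\lesssim\mu^{\gamma-1},\qquad |V_a|\lesssim\mu^{\gamma-1},\qquad |V|\lesssim1+|\log\mu| .
\]
\end{lemma}

\begin{proof}
Since $Y_{-h}(a)=-Y_h(a-h)$, we may take $h>0$. For every $z$,
\[
0\leq Y_h(a+z)\leq Y_h(a)+zY_h'(a)+2M|z|^{1+\alpha}.
\]
The choice $z=\pm Y_h(a)^{1/(1+\alpha)}$ gives $|Y_h'|\lesssim Y_h^\gamma$. Now use $Y_h\geq\mu h$ and \eqref{eq:w}.
\end{proof}

Let $\Phi(y,t)$ be a flow of the vector field $-V$, and set $\Xi=X\circ\Phi$ and $j=\Xi_y=(J\circ\Phi)\Phi_y$. By \eqref{eq:w1}, $\Xi_t=(\Xi-\Phi)/t=u\circ\Xi$. Thus the curves $\Xi(y,\cdot)$ are the characteristics of $u$, and
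\begin{equation}\label{eq:j}
\partial_t\Big(\frac\Xi t\Big)=-\frac{\Phi}{t^2},\qquad j_t=\frac{j-\Phi_y}{t},\qquad j_{tt}=\frac{(V_a\circ\Phi)\,\Phi_y}{t}.
\end{equation}

\begin{lemma}\label{lem:mu}
There is $\mu_0=\mu_0(M,\alpha)>0$ such that $\dot\mu\leq-1/(2M)$ almost everywhere on $\{\mu\leq\mu_0\}$. In particular
\[
\mu\gtrsim\tau,\qquad \int_{t_1}^{t_2}\mu^{\gamma-1}\,dt\lesssim(t_2-t_1)^\gamma\quad\text{for }t_1<t_2\text{ in }I.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:j}, the derivative of $J$ along $\Phi$ is $(J-1)/t+JV_a$. So $\mu$ is locally Lipschitz. Where $\mu<1$, evaluation at a minimum point gives $\dot\mu=-1/t+O(\mu^\gamma)$ almost everywhere. This proves the first claim. Once $\mu\leq\mu_0$, it decreases at rate at least $1/(2M)$ and stays positive on $I$. Hence $\mu\geq\min(\mu_0,\tau/(2M))$.
\end{proof}

\begin{lemma}\label{lem:traj}
Let $u$ be controlled on $I$, let $T=\sup I$, and suppose that $w(t)\to w_*$ in $C^1$ as $t\to T$. Put $J_*=1+w_*'$ and normalize $\Phi(y,T)=y$. Then
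\begin{gather*}
\Phi_y\approx1,\qquad \Phi_y=1+O(\tau^\gamma),\qquad |\Phi-y|\lesssim\tau(1+|\log\tau|),\\
j=\frac tTJ_*(y)+\frac\tau T+O(\tau^{1+\gamma}),\qquad J\circ\Phi\approx j\approx J_*(y)+\tau .
\end{gather*}
\end{lemma}

\begin{proof}
By Lemmas \ref{lem:kernel} and \ref{lem:mu}, $|V_a|\lesssim\tau^{\gamma-1}$ and $|V|\lesssim1+|\log\tau|$. So the normalization is possible and the first line holds. The second follows from the identity $j/t=J_*/T+\int_t^T\Phi_y(y,t')\,t'^{-2}\,dt'$, which is a consequence of \eqref{eq:j}.
\end{proof}

\section{Main results}\label{sec:results}
Let $\mathcal O^s$ be the set of data in $H^s$ whose solution of \eqref{eq:BH} has a finite forward lifespan $T$. The \emph{blowup set} of such a solution is the set of $x$ for which $u_x$ is unbounded in every neighborhood of $(x,T)$. We write $\tau=T-t$.

\begin{theorem}[Main result]\label{thm:main}
Let $3/2<s<11/2$.
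\begin{enumerate}[leftmargin=*]
\item Every $H^s$ solution of \eqref{eq:BH} that blows up at a finite time has a final state $u_*$, and $u_*\in\Sigma^s$. In the notation \eqref{eq:final}, its blowup set is $X_*(\{J_*=0\})$.
\item For every $u_*\in\Sigma^s$ and $T\in\R$ there is an $H^s$ solution on some interval $[T-\eta,T)$ that blows up at $T$ with final state $u_*$. Any two such solutions agree where both are defined.
\item The set $\mathcal O^s$ is open, and $u_0\mapsto(T,u_*)$ is a homeomorphism from $\mathcal O^s$ onto an open subset of $(0,\infty)\times\Sigma^s$.
\item Let $v$ be the Burgers solution with the same blowup time and final state as $u$. There are $\gamma>0$ and diffeomorphisms $\Theta_t$ of $\R$ such that, for $t$ near $T$,
\begin{align*}
|\Theta_t-\id|&\lesssim\tau^2|\log\tau|, & |\Theta_t'-1|&\lesssim\tau^\gamma,\\
|u\circ\Theta_t-v|&\lesssim\tau|\log\tau|, & |u_x\circ\Theta_t-v_x|&\lesssim\tau^\gamma(1+|v_x|).
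\end{align*}
\end{enumerate}
\end{theorem}

\begin{theorem}[Optimality of the range]\label{thm:sharp}
If the final state of an $H^{11/2}$ solution is a simple cusp, then it does not belong to $\Sigma^{11/2}$. Consequently, parts (1) and (2) of Theorem \ref{thm:main} both fail for every $s\geq11/2$.
\end{theorem}

\begin{theorem}[Blowup sets of smooth solutions]\label{thm:sets}
A set $K\subset\R$ is the blowup set of a smooth solution of \eqref{eq:BH} with finite lifespan if and only if it is nonempty, compact and of upper Minkowski dimension zero. There is also a smooth solution whose final state has a jump.
\end{theorem}

\begin{corollary}[Optimal regularity for the stable shock]\label{cor:stable}
If $7/2<s<11/2$, the data whose final state is a simple cusp form a nonempty open set in $H^s$, which is dense in $\mathcal O^s$. If $3/2<s\leq7/2$, the data whose final state has a jump are dense in $\mathcal O^s$. Hence an open set of $H^s$ data leading to $C^{1/3}$ cusps exists if and only if $s>7/2$.
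\end{corollary}

\begin{corollary}[Self-similar profiles]\label{cor:profile}
Let $3/2<s<11/2$.
\begin{enumerate}[leftmargin=*]
\item Suppose the final state of an $H^s$ solution satisfies $u_*(x_*+z)-u_*(x_*)\sim-c_*\sgn(z)|z|^\beta$ as $z\to0$, where $c_*>0$ and $0<\beta<1$. Let $\xi(t)$ be the characteristic ending at $x_*$. Then, locally uniformly in $z$,
\[
\tau^{-\frac{\beta}{1-\beta}}\Big(u\big(\xi(t)+\tau^{\frac1{1-\beta}}z,t\big)-u(\xi(t),t)\Big)\to U(z),\qquad z=-U-\sgn(U)|U/c_*|^{1/\beta}.
\]
\item Let $u_*$ be compactly supported, smooth off finitely many points $x_i$, and equal to $u_*(x_i)-\sgn(x-x_i)|x-x_i|^{\beta_i}$ near $x_i$, where $0<\beta_i<1$. Then $u_*$ is the final state of an $H^s$ solution if and only if each $1/\beta_i$ is an odd integer or exceeds $s-1/2$.
\end{enumerate}
\end{corollary}

A simple cusp satisfies the hypothesis of (1) with $\beta=1/3$, and $U$ is then the rescaled stable profile of \cite{Y1}. In $H^5$, the exponents allowed in (2) are $1/3$ and all $\beta<2/9$.

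\section{$L^2$-estimates}\label{sec:L2}
Write $\Delta_hf=f(\cdot+h)-f$. Suppose that $g_h(a)$ satisfies $g_{-h}(a)=g_h(a-h)$, and that $\|g_h\|_{C^1}$ is integrable in $h$. Symmetrizing under $(a,h)\mapsto(a+h,-h)$ gives, for $f\in H^1$,
\begin{equation}\label{eq:sym}
-\iint f'\,g_h\,\Delta_hf\,dh\,da=\frac12\iint g_h\,(\Delta_hf)'\,\Delta_hf\,dh\,da=-\frac14\iint g_h'\,|\Delta_hf|^2\,dh\,da .
\end{equation}
This is at most $\|f\|_2^2\int\|g_h'\|_\infty\,dh$ in absolute value.

\begin{proposition}\label{prop:diff}
If $u_1,u_2$ are $(M,\alpha)$-controlled on $I$, then for all $t,t_1\in I$,
\[
\|w_1(t)-w_2(t)\|_2\lesssim\|w_1(t_1)-w_2(t_1)\|_2 .
\]
\end{proposition}

\begin{proof}
Let $f=w_1-w_2$ and $X^\theta=X_2+\theta f$. For a test function $\zeta$ we have $t\int\zeta u\,dx=\int\zeta(X)wJ\,da$. After an integration by parts, the derivative of the right side in the direction $f$ is $\int\zeta(X)f\,da$. Since $|X^\theta-a|\leq M$, we have $\|\zeta(X^\theta)\|_2\lesssim\|\zeta\|_{H^1}$. Hence
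\begin{equation}\label{eq:weak}
\|X_1^{-1}-X_2^{-1}\|_{H^{-1}}\lesssim\|w_1-w_2\|_2 .
\end{equation}
This argument needs only $J_1,J_2\geq0$.

We now pair the difference of the equations \eqref{eq:w} with $f$. We have $\Psi(Y_h^1)-\Psi(Y_h^0)=g_h\Delta_hf$, where $Y^\theta_h=\Delta_hX^\theta$ and $g_h=\int_0^1k(Y_h^\theta)\,d\theta$. The proof of Lemma \ref{lem:kernel} applies to $X^\theta$, whose derivative is $\gtrsim\tau$. By \eqref{eq:sym}, this term contributes $O(\tau^{\gamma-1}\|f\|_2^2)$. The difference of the last terms in \eqref{eq:w} is $t$ times
\[
f'E_1(X_1)+J_2\big(E_1(X_1)-E_1(X_2)\big)+J_2(E_1-E_2)(X_2).
\]
It contributes $O(\|f\|_2^2)$, by an integration by parts for the first summand and by \eqref{eq:E} and \eqref{eq:weak} for the other two. Gr\"onwall's inequality finishes the proof.
\end{proof}

\section{Bounds on forcing terms}\label{sec:forcing}
In this section $s>3/2$ is arbitrary, and $u$ is a controlled $H^s$ solution at a fixed time. The scales $r,\rho,\lambda$ are dyadic numbers at most $1$.

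\subsection{Norms}
Let $n$ be the least even integer with $n\geq8$ and $n>s+2$. Fix an even $\chi\in C_c^\infty(-\frac12,\frac12)$ with $\chi\geq0$ and $\chi''(0)\neq0$, and put
\[
\varphi=\chi^{(n)},\qquad P_rf(a)=\int\varphi(z)f(a+rz)\,dz .
\]
The operator $P_r$ annihilates polynomials of degree less than $n$. Since $\widehat\varphi(\xi)\neq0$ for $0<|\xi|\leq2$,
\[
\|w\|_{H^s}^2\approx\|w\|_2^2+\sum_rr^{-2s}\|P_rw\|_2^2 .
\]
Fix $\epsilon>0$, sufficiently small in terms of $s$. A \emph{weight} is a positive sequence $c(r)$ with $2^{-\epsilon}\leq c(r/2)/c(r)\leq2^\epsilon$. We set
\[
\|w\|_c=\frac{\|w\|_2}{c(1)}+\sup_r\frac{\|P_rw\|_2}{r^sc(r)} .
\]
No constant below depends on the weight. The frequency envelope of $w\in H^s$ is the weight
\[
c_w(r)=r^\epsilon(1+\|w\|_2)+\sum_\rho\min(r/\rho,\rho/r)^\epsilon\rho^{-s}\|P_\rho w\|_2 .
\]
It satisfies $\|w\|_{c_w}\leq2$ and $\|c_w\|_{\ell^2}\leq C_s(1+\|w\|_{H^s})$, and $w\mapsto c_w$ is continuous from $H^s$ to $\ell^2$.

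We measure the local roughness of $J$ by
\[
\omega(a,\rho)=\rho\inf_{\deg Q\leq n-2}\ \sup_{B(a,\rho)}|J-Q| .
\]
On $B(a,\rho)$, the function $X$ is within $\omega(a,\rho)$ of a polynomial of degree less than $n$. By Lemma \ref{lem:approx},
\begin{equation}\label{eq:omega}
\|\omega(\cdot,\rho)\|_2\lesssim\rho^sc(\rho)\|w\|_c,\qquad \Big\|\sup_{B(\cdot,1)}|w'|\Big\|_2\lesssim c(1)\|w\|_c .
\end{equation}
Finally, fix $\kappa\geq4$, on which constants may now depend, and define
\[
\sigma(a,\rho)=\begin{cases}\max_{B(a,\rho)}J&\text{if }\max_{B(a,\rho)}J\geq\kappa\min_{B(a,\rho)}J,\\0&\text{otherwise,}\end{cases}
\qquad S(\rho)=\|\sigma(\cdot,\rho)\|_2 .
\]

\subsection{A local chain rule}
\begin{lemma}\label{lem:chain}
Let $r\leq\lambda$, and let $Y\in C^1(B(a,\lambda))$ satisfy $|Y'|\leq L$ with $L>0$. Let $e(\rho)$ be the uniform distance on $B(a,\rho)$ from $Y$ to the polynomials of degree less than $n$. Suppose that $|F^{(i)}(y)|\leq\Gamma(L\lambda)^{2-i}$ for $2\leq i\leq n$ and $|y-Y(a)|\leq2L\lambda$. Then
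\[
\big|P_rF(Y)(a)-F'(Y(a))P_rY(a)\big|\lesssim\Gamma L\Big[r\sum_{r\leq\rho\leq\lambda}\Big(\frac r\rho\Big)^{n-1}e(\rho)+\Big(\frac r\lambda\Big)^nL\lambda^2\Big].
\]
\end{lemma}

\begin{proof}
After subtracting an affine function, $F$ and $F'$ vanish at $Y(a)$. Let $Q_\rho$ be a polynomial that realizes $e(\rho)$. Since $e(\rho)\leq L\rho$, we have $|Q_\rho-Y(a)|\leq2L\rho$ on $B(a,\rho)$. On $B(a,r)$ it follows that $|F(Y)-F(Q_r)|\lesssim\Gamma Lr\,e(r)$.

It remains to bound $P_rF(Q_r)(a)$. Put $Z=L\lambda^{2-n}+\sum_{r\leq\rho\leq\lambda}\rho^{1-n}e(\rho)$. Then $L\lambda^{2-n}\leq Z\lesssim Lr^{2-n}$, so there is a dyadic $R\in[r,\lambda]$ with $LR^{2-n}\approx Z$. Apply Markov's inequality to $Q_R-Y(a)$ and to the differences $Q_{\rho/2}-Q_\rho$. For $1\leq i\leq n-1$ we get, on $B(a,r)$,
\[
|Q_r^{(i)}|\lesssim LR^{1-i}+\sum_{r<\rho\leq R}\rho^{-i}e(\rho)\lesssim LR^{1-i}+R^{n-1-i}Z\lesssim LR^{1-i}.
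\]
Since $Q_r^{(n)}=0$, Fa\`a di Bruno's formula yields
\[
|P_rF(Q_r)(a)|\lesssim r^n\sup_{B(a,r)}|F(Q_r)^{(n)}|\lesssim r^n\sum_{i=2}^n\Gamma(L\lambda)^{2-i}L^iR^{i-n}\lesssim r^n\Gamma LZ.\qedhere
\]
\end{proof}

\subsection{Scales at which $Y_h$ is far from constant}
Let $h>0$. Call $\rho$ \emph{bad} at $a$ if $\rho\sup_{B(a,\rho)}|Y_h'|>Y_h(a)/4$, and \emph{good} otherwise. Scales below a good scale are good. Put $\mathfrak b_h(a,\rho)=\rho\sup_{B(a,\rho)}|Y_h'|$ if $\rho$ is bad, and $\mathfrak b_h(a,\rho)=0$ otherwise. Put also $\omega_h(a,\rho)=\omega(a,\rho)+\omega(a+h,\rho)$.

\begin{lemma}\label{lem:bad}
There is a power of two $N=N(n,\kappa)$ such that, for $\rho\leq\rho_0:=1/(4N)$,
\[
\mathfrak b_h(a,\rho)\lesssim\rho\Lambda_h\,\omega_h(a,N\rho)+\rho\,\sigma(a,N\rho)\one_{\{h\leq N\rho\}} .
\]
\end{lemma}

\begin{proof}
Let $\rho$ be bad and write $\mathfrak b=\mathfrak b_h(a,\rho)$, so that $Y_h(a)\leq4\mathfrak b$. Lemma \ref{lem:kernel} gives $\mathfrak b\leq\rho\Lambda_he^{\rho\Lambda_h}Y_h(a)$, and hence $\rho\Lambda_h\gtrsim1$. So it suffices to prove the bound without the factor $\rho\Lambda_h$. We choose $N_1$ large and then $N\geq2N_1$. In this proof $C$ depends only on $n$.

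\emph{Case 1: $h\geq R:=N_1\rho$.} Norms on polynomials of bounded degree are equivalent, and $J>0$. Therefore
\[
R\max_{B(a,R)}J\leq C\int_a^{a+R}J+C\omega(a,R)\leq CY_h(a)+C\omega(a,R).
\]
The same holds at $a+h$, using the interval $[a+h-R,a+h]$. Since $Y_h'=\Delta_hJ$, we obtain $N_1\mathfrak b\leq C\mathfrak b+C\omega_h(a,R)$. Take $N_1\geq2C$.

\emph{Case 2: $h<N_1\rho$.} Let $\bar J=\max_{B(a,N\rho)}J$, and let $Q$ realize $\omega(a,N\rho)$, with error $e=\omega(a,N\rho)/(N\rho)$. Markov's inequality gives $|Q'|\leq C(\bar J+e)/(N\rho)$ on $B(a,N\rho)$. Since $|Y_h'|\leq h\max|Q'|+2e$ on $B(a,\rho)$,
\[
\mathfrak b\leq Ch\bar J/N+C\omega(a,N\rho).
\]
If $\sigma(a,N\rho)=\bar J$, this is the required bound. Otherwise $h\bar J\leq\kappa Y_h(a)\leq4\kappa\mathfrak b$, and the first term is absorbed once $N\geq8C\kappa$.
\end{proof}

\subsection{The forcing terms}
Let $G$ be an antiderivative of $E$, and define
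\[
\mathcal E_h=P_r\Psi(Y_h)-k(Y_h)P_rY_h,\qquad \mathcal E^{\mathrm{far}}=P_rG(X)-E(X)P_rX .
\]

\begin{proposition}\label{prop:force}
For $r\leq\rho_0$,
\[
\|\mathcal E^{\mathrm{far}}\|_2+\int\|\mathcal E_h\|_2\,dh\lesssim\mu^{\gamma-1}r^{s+1}c(r)\|w\|_c+\sum_{r\leq\rho\leq\rho_0}\Big(\frac r\rho\Big)^n\rho^2S(N\rho).
\]
\end{proposition}

\begin{proof}
For $\mathcal E^{\mathrm{far}}$, apply Lemma \ref{lem:chain} with $Y=X$, $F=G$, $\lambda=1$, $L=1+M$ and
\[
\Gamma(a)=C\sum_{1\leq i<n}\sup_{B(a,C)}|E^{(i)}| .
\]
By \eqref{eq:E}, $\|\Gamma\|_\infty\lesssim1$ and $\|\Gamma\|_2\lesssim\|w\|_2\leq c(1)\|w\|_c$. The bound follows from \eqref{eq:omega}, because $n-1>s+\epsilon$.

For $\mathcal E_h$ we may take $0<h\leq h_0$ by symmetry. Write $Y=Y_h$. We claim that
\begin{equation}\label{eq:point}
|\mathcal E_h(a)|\lesssim\sum_{r\leq\rho\leq\rho_0}\Big[r\Lambda_h\Big(\frac r\rho\Big)^{n-1}\omega_h(a,\rho)+\Big(\frac r\rho\Big)^n\mathfrak b_h(a,\rho)\Big]+r^n\Lambda_h\sup_{B(a,1)}|Y'| .
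\end{equation}

Suppose first that $r$ is bad at $a$. Then $\bar Y:=\max_{B(a,r)}Y\leq5\mathfrak b_h(a,r)$. Write
\[
\mathcal E_h(a)=P_r\big[\Psi(Y)-k(\bar Y)Y\big](a)+\big(k(\bar Y)-k(Y(a))\big)P_rY(a).
\]
For $0<y\leq\bar Y$ we have $|k(y)-k(\bar Y)|\lesssim\log(\bar Y/y)$. Integration gives $|\Psi(y)-k(\bar Y)y|\lesssim\bar Y$. Also $\log(\bar Y/Y(a))\leq r\Lambda_h$ and $|P_rY(a)|\lesssim\omega_h(a,r)$. So \eqref{eq:point} holds.

Suppose next that $r$ is good. Let $\lambda\leq\rho_0$ be the largest good scale, and let $L=\sup_{B(a,\lambda)}|Y'|$, which we may assume positive. Lemma \ref{lem:chain} applies to $F=\Psi$ with $\Gamma=C/Y(a)$ and $e\leq\omega_h$. Since $Y\approx Y(a)$ on $B(a,\lambda)$, we have $\Gamma L\lesssim\min(\Lambda_h,1/\lambda)$. If $\lambda<\rho_0$, the last term of Lemma \ref{lem:chain} is $\lesssim(r/\lambda)^n\mathfrak b_h(a,2\lambda)$. If $\lambda=\rho_0$, it is $\lesssim r^n\Lambda_hL$. This proves \eqref{eq:point}.

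Now take the $L^2$-norm of \eqref{eq:point}, insert Lemma \ref{lem:bad} and \eqref{eq:omega}, and integrate in $h$ using Lemma \ref{lem:kernel}.
\end{proof}

\section{Closure of the estimates}\label{sec:closure}

\subsection{Propagation of weights}
\begin{proposition}\label{prop:energy}
Let $s>3/2$, let $u$ be an $H^s$ solution that is $(M,\alpha)$-controlled on $I$, and let $c$ be a weight. Suppose that
\begin{equation}\label{eq:hypS}
\int_I\rho\,S(\rho,t)\,dt\leq D\rho^sc(\rho)\quad\text{for all }\rho.
\end{equation}
Then for all $t,t_1\in I$,
\[
\|w(t)\|_c\leq\big(C_0\|w(t_1)\|_c+CD\big)\exp\big(C|t-t_1|^\gamma\big),
\]
where $C_0$ does not depend on $M$ or $\alpha$. If $s<3$, this holds with $D=0$ without assuming \eqref{eq:hypS}.
\end{proposition}

\begin{proof}
We may add a positive constant to $c$ and let it tend to zero at the end. So we may assume that $\|w(t)\|_c$ is locally bounded. For $r\leq\rho_0$, the function $f=P_rw=P_rX$ solves
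\[
f_t=\frac ft+\partial_a\Big[\int k(Y_h)\Delta_hf\,dh+tE(X)f+\int\mathcal E_h\,dh+t\mathcal E^{\mathrm{far}}\Big].
\]
Pair this with $f$. By \eqref{eq:sym} and Lemma \ref{lem:kernel}, the terms that are linear in $f$ contribute $O(\mu^{\gamma-1}\|f\|_2^2)$. For the others we use Proposition \ref{prop:force} and $\|f'\|_2\lesssim r^{-1}\|\omega(\cdot,r)\|_2$. The result is
\begin{equation}\label{eq:ode}
\Big|\frac d{dt}\frac{\|P_rw\|_2^2}{r^{2s}c(r)^2}\Big|\lesssim\mu^{\gamma-1}\|w\|_c^2+\frac{\|w\|_c}{r^{s+1}c(r)}\sum_{r\leq\rho\leq\rho_0}\Big(\frac r\rho\Big)^n\rho^2S(N\rho).
\end{equation}
By \eqref{eq:hypS}, the time integral of the sum is $\lesssim Dr^{s+1}c(r)$. The scales $r>\rho_0$ are controlled by $\|w\|_2$, which satisfies $\frac d{dt}\|w\|_2=\|w\|_2/t$. Let $\mathcal M(t)$ be the supremum of $\|w\|_c$ between $t_1$ and $t$. We obtain
\[
\mathcal M(t)^2\leq C_0\|w(t_1)\|_c^2+C\Big|\int_{t_1}^t\mu^{\gamma-1}\mathcal M^2\,dt'\Big|+CD\,\mathcal M(t).
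\]
Gr\"onwall's inequality and Lemma \ref{lem:mu} give the first claim.

For the second, let $e(a,\rho)$ be the uniform distance on $B(a,4\rho)$ from $J$ to the affine functions. If $Q$ realizes it, then $Q+e$ is nonnegative on $B(a,4\rho)$, so it varies by a factor at most $2$ on $B(a,\rho)$. Hence
\begin{equation}\label{eq:glaeser}
\max_{B(a,\rho)}J\leq2\min_{B(a,\rho)}J+4e(a,\rho),\qquad\text{and so}\qquad\sigma(a,\rho)\leq8e(a,\rho).
\end{equation}
If $s<3$, Lemma \ref{lem:approx} gives $\rho S(\rho)\lesssim\rho^sc(\rho)\|w\|_c$ for $\rho\leq1/4$. The last term of \eqref{eq:ode} is then $O(\|w\|_c^2)$.
\end{proof}

\subsection{The size of $S$}
\begin{lemma}\label{lem:S}
Let $u$ be $(M,\alpha)$-controlled on $I$.
\begin{enumerate}[leftmargin=*]
\item Suppose that, for some $m>0$ and $M_1\geq2$ and for all $a,\rho,t$,
\begin{equation}\label{eq:flat}
\max_{B(a,\rho)}J\leq M_1\Big(\min_{B(a,\rho)}J+\rho^m\Big).
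\end{equation}
Then $\int_I\rho S\,dt\lesssim_{M_1}\rho^{2m+1}$ for $\kappa=2M_1$.
\item If $\|w\|_{H^4}\leq M_1$ on $I$ and $4<p<5$, then $\int_I\rho S\,dt\lesssim_{M_1,p}\rho^{3+p/2}$ for $\kappa=4$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Where $\sigma\neq0$ we have $\mu\leq\sigma\leq2M_1\rho^m$. By Lemma \ref{lem:mu}, this happens during a time $O(\rho^m)$. At such points also $\sup_{B(a,1)}|w'|\geq3/5$, so the $C^{1,\alpha}$ bound forces $\int_{B(a,2)}w^2\gtrsim1$. These points therefore form a set of measure $O(1)$, and $S\lesssim\rho^m$.

(2) By \eqref{eq:glaeser}, $\sigma\lesssim\rho^2$. So $S\neq0$ only during a time $O(\rho^2)$. Moreover,
\[
\sigma(a,\rho)^2\lesssim\Big(\int_{B(a,\rho)}|(J^{2/p})'|\Big)^p\lesssim\rho^{p-1}\int_{B(a,\rho)}|J'|^pJ^{2-p}.
\]
Integrating in $a$ and using Lemma \ref{lem:bernis} gives $S^2\lesssim\rho^p$.
\end{proof}

\begin{proposition}\label{prop:apriori}
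Let $3/2<s<11/2$. Let $u$ be an $H^s$ solution that is $(M,\alpha)$-controlled on $I$, with $\|w(t_1)\|_{H^s}\leq M$ for some $t_1\in I$. Then for all $t\in I$,
\begin{equation}\label{eq:envelope}
\|P_rw(t)\|_2\lesssim r^sc_{w(t_1)}(r),\qquad \|w(t)\|_{H^s}\lesssim1 .
\end{equation}
\end{proposition}

\begin{proof}
We apply Proposition \ref{prop:energy} with $c=c_{w(t_1)}\geq r^\epsilon$, in four successive ranges of $s$. For $s\leq2.9$ there is nothing to check. For $2.9<s\leq3.7$, the first range bounds $J$ in $C^{1,0.4}$. By \eqref{eq:glaeser}, \eqref{eq:flat} holds with $m=1.4$, and \eqref{eq:hypS} follows since $2m+1>3.7$. For $3.7<s\leq4$, the second range bounds $J$ in $C^2$, and we take $m=2$. For $4<s<11/2$, we use the $H^4$ bound and Lemma \ref{lem:S}(2) with $3+p/2>s+\epsilon$.
\end{proof}

We will use \eqref{eq:envelope} in the following way. Suppose the data $w(t_1)$ of a uniformly controlled family lie in a compact subset of $H^s$. Then their envelopes have uniformly small tails in $\ell^2$. So, among the functions $w(t)$ of this family, \emph{convergence in $L^2$ implies convergence in $H^s$}.

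\begin{lemma}\label{lem:time}
Let $s>3/2$, $\alpha=\min(s-\frac32,\frac12)$ and $M_0\geq1$. There are $M$ and $\eta>0$ with the following property. Let $t_1\in[M_0^{-1},M_0]$, $\|w_1\|_{H^s}\leq M_0$ and $1+w_1'>0$. Then the solution with $w(t_1)=w_1$ exists on $[t_1-\eta,t_1]$, and it is $(M,\alpha)$-controlled on the part of $[t_1-\eta,t_1+\eta]$ where it exists.
\end{lemma}

\begin{proof}
Let $s'=\min(s,2.9)$. As long as the solution is $(M,\alpha)$-controlled, Proposition \ref{prop:energy} with index $s'$ gives
\[
\|w\|_2+\|w\|_{C^{1,\alpha}}\leq C_s(1+M_0)\exp(C_M\eta^\gamma).
\]
Choose $M\geq2M_0$ with $M\geq4C_s(1+M_0)$, and then $\eta$ small. The bound $J\leq1+M$ keeps $1-tu_x$ away from zero, so a continuity argument gives the control. By \eqref{eq:dict} and Appendix \ref{ap:facts}, the solution continues while $\mu$ is bounded below. For $t\leq t_1$, Lemma \ref{lem:mu} gives $\mu(t)\geq\min(\mu_0,\mu(t_1))$.
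\end{proof}

\subsection{Every blowup solution is controlled}
\begin{proposition}\label{prop:control}
Let $s>3/2$, and let $u$ be an $H^s$ solution that blows up at $T<\infty$. Then $\|u\|_{H^s}\lesssim\tau^{-C}$. Moreover, let $\delta>0$ be sufficiently small and translate time so that $T=\delta$. Then $u$ is $(M,\alpha)$-controlled on $[T/2,T)$ for some $M$ and $\alpha$.
\end{proposition}

\begin{proof}
Here constants depend on $u$. Fix $t_0$ in the lifespan with $T-t_0\leq1/2$, and put $\alpha_0=\min(s-\frac32,\frac12)$. Let $0<d'\leq d\leq1$. Splitting the kernel at distances $d'$ and $d$, and integrating the smoothly truncated outer part by parts, gives
\begin{equation}\label{eq:H}
|H[u_x](x)|\lesssim d'^{\alpha_0}\|u\|_{H^s}+\Big(1+\log\frac d{d'}\Big)\sup_{B(x,d)}|u_x|+d^{-3/2}\|u\|_2 .
\end{equation}
In this proof we label the characteristics by $\Xi(y,t_0)=y$. Since $\Xi_{tt}=H[u]\circ\Xi$, the functions $j=\Xi_y$ and $p=j_t/j=u_x\circ\Xi$ satisfy
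\begin{equation}\label{eq:ric}
j_{tt}=j\,H[u_x]\circ\Xi,\qquad p_t=-p^2+H[u_x]\circ\Xi .
\end{equation}

\emph{Step 1: the rate.} Put
\[
\bar\nu(t)=1+\sup_{[t_0,t]}\|u_x\|_\infty,\qquad \mathcal I(t)=1+\int_{t_0}^t\|u_x\|_\infty\,dt',\qquad \nu(t)=-\min_xu_x .
\]
Then $\bar\nu\to\infty$. Since $\mathcal I(t)\leq\mathcal I(t_1)+(T-t_1)\bar\nu(t)$ for all $t_1<t$, we have $\mathcal I=o(\bar\nu)$. By \eqref{eq:KP}, $\|u\|_{H^s}\lesssim e^{C\mathcal I}$. So \eqref{eq:H} with $d=1$ gives $\|H[u_x]\|_\infty\lesssim\bar\nu\mathcal I=o(\bar\nu^2)$.

At late times \eqref{eq:ric} shows that $p_t<0$ wherever $p\geq\bar\nu/4$. Since $\bar\nu$ increases to infinity, $\max u_x\leq\bar\nu/4$ near $T$. Hence there are arbitrarily late times at which $\bar\nu=1+\nu$. Also $|\dot\nu-\nu^2|\leq\|H[u_x]\|_\infty$ almost everywhere, so $\nu$ increases while $\nu>\bar\nu/2$. Thus $\bar\nu=1+\nu$ from some time on, and
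\[
\frac d{dt}\frac1\nu=-1+O(\mathcal I/\nu).
\]
This gives first $\nu\sim1/\tau$, then $\mathcal I\lesssim|\log\tau|$, and then $\nu=1/\tau+O(|\log\tau|)$. Therefore
\[
\|u\|_{H^s}\lesssim\tau^{-C},\qquad \|H[u_x]\|_\infty\lesssim\tau^{-1}|\log\tau|,\qquad j\gtrsim\tau .
\]

\emph{Step 2: H\"older bounds.} The function $\tau\|H[u_x]\|_\infty$ is integrable. Integrating \eqref{eq:ric} twice and using Gr\"onwall's inequality gives $j\lesssim1$, and then $|j_t|\lesssim|\log\tau|^2$. The formulas $j=\exp\int p\,dt$ and $j_t=jp$ show that the $C^{\alpha_0}$-seminorms of $j$ and $j_t$ are $O(\tau^{-C})$.

We use the following observation. If $|g_t|\lesssim\tau^{\theta-1}$ for some $\theta>0$, and the $C^{\alpha_0}$-seminorm of $g$ is $O(\tau^{-C})$, then $g$ is uniformly H\"older with some positive exponent. Indeed, for nearby $y,y'$ put $\tau_1=|y-y'|^{\alpha_0/(2C)}$. Use the seminorm when $\tau\geq\tau_1$, and compare with the time $T-\tau_1$ otherwise. In particular $j$ is bounded in $C^{\alpha_1}$ for some $\alpha_1>0$.

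Let $\theta>0$ be small. If $j(y,t)\leq\tau^\theta$, then $|j_{tt}|\lesssim\tau^{\theta-1}|\log\tau|$. Otherwise $j\geq\tau^\theta/2$ within a distance $\approx\tau^{\theta/\alpha_1}$ of $y$. Then $|u_x|\lesssim\tau^{-\theta}|\log\tau|^2$ within a distance $d\approx\tau^{\theta+\theta/\alpha_1}$ of $\Xi(y,t)$. So \eqref{eq:H}, with $d'$ a high power of $\tau$, gives $|j_{tt}|\lesssim\tau^{-1/2}$. In both cases $|j_{tt}|\lesssim\tau^{\theta/2-1}$. Hence $j_t$ is also bounded and uniformly H\"older.

\emph{Step 3: the shear.} Translate time so that $T=\delta$. The $y$-derivative of $A\circ\Xi=\Xi-t\Xi_t$ is, for $0\leq t<T$,
\[
j-tj_t=j(y,0)-\int_0^tt'j_{tt}\,dt'\geq C^{-1}\delta-C\delta^{1+\theta/2}.
\]
This is positive for small $\delta$. So $1-tu_x>0$, the map $A\circ\Xi$ is uniformly bi-Lipschitz, and $J\circ A\circ\Xi=j/(j-tj_t)$ is bounded and uniformly H\"older. Together with \eqref{eq:dict}, this is the claim.
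\end{proof}

\section{Proof of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(1) Normalize time as in Proposition \ref{prop:control}. By \eqref{eq:wt}, $w(t)$ has a limit $w_*$ in $L^2$ as $t\to T$. By Proposition \ref{prop:apriori}, the convergence holds in $H^s$. Since $u_x$ is unbounded, \eqref{eq:dict} shows that $w_*\in\mathcal W^s$. It also shows that the blowup set is $X_*(\{J_*=0\})$. Define $u_*$ by \eqref{eq:final} with $\delta=T$. By \eqref{eq:weak}, $u(t)\to u_*$ in $H^{-1}$. Also $\|u(t)\|_2=\|w(t)\|_2/t\to\|w_*\|_2/T=\|u_*\|_2$. So $u(t)\to u_*$ in $L^2$.

(2) Let $u_*\in\Sigma^s_\delta$ correspond to $w_*$. We may take $T=\delta$. For $i\geq2$ let $w_i$ be the solution with
\begin{equation}\label{eq:approx}
w_i(T)=(1-1/i)\,w_*,\qquad\text{so that}\qquad J_i(\cdot,T)=(1-1/i)J_*+1/i>0 .
\end{equation}
By Lemma \ref{lem:time}, these solutions are uniformly controlled on a common interval $[T-\eta,T]$. By Propositions \ref{prop:diff} and \ref{prop:apriori}, they converge in $C([T-\eta,T];H^s)$ to some $w$ with $w(T)=w_*$. Lemma \ref{lem:mu} gives $\mu_i\gtrsim\tau$. Since inversion is continuous, $u_i$ converges in $H^s$, locally uniformly on $[T-\eta,T)$. The limit solves \eqref{eq:BH}. It blows up at $T$ because $\mu\to0$, and its final state is $u_*$ as in (1).

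Now take two solutions with the same blowup time and final state, and apply Proposition \ref{prop:control} to both with the same $\delta$. They have the same $w_*$ by \eqref{eq:final}. Letting $t_1\to T$ in Proposition \ref{prop:diff} shows that they agree near $T$. By local uniqueness they agree wherever both are defined.

(3) Let $u_0\in\mathcal O^s$, and let $u_{0,i}\to u_0$ in $H^s$. Normalize time for $u$ as in (1), and use the same translation for the solutions $u_i$. For each $t_1\in[T/2,T)$ we have $w_i(t_1)\to w(t_1)$ in $H^s$. Since $w$ is bounded in $H^s$, Lemma \ref{lem:time} applies to $w_i(t_1)$ for large $i$, with $M$ and $\eta$ independent of $t_1$.

Take $t_1$ so close to $T$ that $\mu(t_1)<\min(\mu_0,\eta/(2M))$. By Lemma \ref{lem:mu}, for large $i$ the solution $u_i$ blows up at a time $T_i\in(t_1,t_1+2M\mu_i(t_1)]$. So $\mathcal O^s$ is open. Letting $t_1\to T$ shows that $T_i\to T$. Together with \eqref{eq:wt}, it also shows that $w_i(T_i)\to w_*$ in $L^2$. By \eqref{eq:envelope} the convergence holds in $H^s$. Well-posedness of the Burgers equation then gives convergence of the final states in $\Sigma^s_{T/2}$.

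The map is injective by (2). Let $(T,u_*)$ be the image of $u_0$, and suppose $(T_i,u_{*,i})\to(T,u_*)$. Fix a small $\delta$, so that $w_{*,i}\to w_*$ in $\mathcal W^s$, and place all blowup times at $\delta$. The solutions built in (2) are uniformly controlled on a common interval $[\delta-\eta,\delta)$ with $\eta<T$. They satisfy \eqref{eq:envelope} with the envelopes of $w_{*,i}$. By Proposition \ref{prop:diff}, they converge in $H^s$ at time $\delta-\eta$. By local well-posedness, for large $i$ they extend back to the time $\delta-T_i$, where they converge to $u_0$. So the image is open and the inverse is continuous.

(4) The characteristics of $v$ are $\bar\Xi=y+tw_*(y)/T$. They satisfy the first two identities in \eqref{eq:j} with $\Phi=y$, and $\bar\Xi=\Xi$ at time $T$. Put $\bar j=\bar\Xi_y=(tJ_*+\tau)/T$. Lemma \ref{lem:traj} gives
\[
|\Xi-\bar\Xi|\lesssim\tau^2|\log\tau|,\quad |\Xi_t-\bar\Xi_t|\lesssim\tau|\log\tau|,\quad j=\bar j\,(1+O(\tau^\gamma)),\quad j_t=\bar j_t+O(\tau^\gamma).
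\]
Take $\Theta_t=\Xi\circ\bar\Xi^{-1}$, and use $u_x\circ\Xi=j_t/j$, $v_x\circ\bar\Xi=\bar j_t/\bar j$ and $1/\bar j=1-tv_x\circ\bar\Xi$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:stable}]
By Theorem \ref{thm:main}, it suffices to prove the corresponding statements in $\mathcal W^s$. If $s>7/2$, then $H^s\subset C^3$, so having a unique and nondegenerate minimum of $w'$ is an open condition.

Smooth elements of this kind are dense for every $s>3/2$. Indeed, approximate $w\in\mathcal W^s$ by $\tilde w\in C_c^\infty$, and let $a_0$ minimize $\tilde w'$. Add a small test function whose derivative has a unique, nondegenerate minimum at $a_0$. Then multiply by a constant close to $1$ to return to $\mathcal W^s$.

Finally, let $w_*$ be such a smooth element, with $a_0=0$. Let $0\leq\zeta\leq1$ be a cutoff equal to $1$ near $0$. By scaling, the functions $\zeta(ia)J_*(a)$ are bounded in $H^{5/2}$, and they tend to $0$ in $L^1\cap L^2$. By Mazur's lemma, convex combinations $g_i$ of them tend to $0$ in $H^{5/2}\cap L^1$. Fix a test function $\zeta_0\geq0$ of integral $1$, supported away from $0$. The function $J_*-g_i+(\int g_i)\zeta_0$ is nonnegative and vanishes near $0$. It defines an element of $\mathcal W^{7/2}$ whose final state has a jump, and these elements tend to $w_*$.
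\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:profile}]
(1) Since $u_*$ is continuous at $x_*$, there is a single $y_0$ with $X_*(y_0)=x_*$. By \eqref{eq:final}, the hypothesis means that $J_*(y_0)=0$ and
\[
X_*(y_0+\eta)-x_*\sim\sgn(\eta)\,|\eta/(c_*T)|^{1/\beta}\qquad\text{as }\eta\to0 .
\]
Take $\eta=T\tau^{\beta/(1-\beta)}\zeta$ with $\zeta$ bounded, and integrate $j$ and $j_t$ from $y_0$ to $y_0+\eta$. By Lemma \ref{lem:traj} and \eqref{eq:j}, the increments of $\Xi$ and of $\Xi_t$ are
\[
\tau^{\frac1{1-\beta}}\big(\zeta+\sgn(\zeta)|\zeta/c_*|^{1/\beta}+o(1)\big)\qquad\text{and}\qquad-\tau^{\frac\beta{1-\beta}}(\zeta+o(1)).
\]
This is the claim, with $U=-\zeta$.

(2) For small $\delta$, the graph of $u_*$ is also a graph over $a=x-\delta u_*$. Near $x_i$, after translations, $a=-\delta u_*-\sgn(u_*)|u_*|^{1/\beta_i}$. Inversion preserves local $H^s$ regularity. So $w_*\in H^s$ if and only if each function $\sgn(z)|z|^{1/\beta_i}$ is locally in $H^s$, which is the stated condition.
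\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Take $s=11/2$, so that $n=8$. Normalize time as in Proposition \ref{prop:control}, and suppose for contradiction that $w_*\in H^{11/2}$. After a translation, the zero of $J_*$ is at $0$. Put $\beta_0=J_*''(0)/2>0$. By Theorem \ref{thm:main}, $w$ is bounded in $H^5\subset C^{4,1/2}$. Fix $L>1$. We compare $P_rw(0,t)$ at the times $\tau=L^2r^2$ and $\tau=r^2/L^2$ as $r\to0$.

\emph{Step 1: both values are small.} By Lemma \ref{lem:traj}, $J(a,t)\approx\tau+\min(1,a^2)$. For large $\kappa$, it follows that $\sigma(a,\rho)=0$ unless $\tau<\rho^2$ and $|a|<2\rho$. Hence
\begin{equation}\label{eq:Ssharp}
S(\rho,t)\lesssim\rho^{5/2}\one_{\{\tau<\rho^2\}} .
\end{equation}
The approximations \eqref{eq:approx} satisfy the same bounds, with $\tau+1/i$ in place of $\tau$.

On $[T/2,T-L^2r^2]$, \eqref{eq:Ssharp} gives \eqref{eq:hypS} with $D\lesssim1$ and $c(\rho)=c_{w(T/2)}(\rho)+(\rho/(Lr))^\epsilon$. We apply Proposition \ref{prop:energy} to $w$, starting from $T/2$. On $[T-r^2/L^2,T]$, it gives \eqref{eq:hypS} with $D\lesssim1$ and $c(\rho)=c_{w_*}(\rho)+(r/(L\rho))^\epsilon$. There we apply Proposition \ref{prop:energy} to $w_i$, starting from $T$, and let $i\to\infty$. The limit is $w$ by uniqueness.

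Since $|P_rw(0)|\lesssim\omega(a,2r)$ for $|a|\leq r$, we have $|P_rw(0)|\lesssim r^{-1/2}\|\omega(\cdot,2r)\|_2$. Envelopes tend to zero at small scales. So \eqref{eq:omega} gives, at both times,
\begin{equation}\label{eq:small}
\limsup_{r\to0}r^{-5}|P_rw(0,t)|\leq CL^{-\epsilon},
\end{equation}
with $C$ independent of $L$.

\emph{Step 2: the evolution in between.} Let $\tau=\beta_0T\vartheta r^2$, with $\vartheta$ in a compact subset of $(0,\infty)$. The following limits are uniform in $\vartheta$. By Lemma \ref{lem:traj}, locally uniformly in $z$,
\begin{equation}\label{eq:rescale}
r^{-2}J(rz,t)\to\beta_0(\vartheta+z^2).
\end{equation}
By \eqref{eq:w} and the $C^{4,1/2}$ bound,
\[
\partial_tP_rw(0,t)=\frac1r\iint\varphi'(z)\Psi\big(X(rz)-X(b)\big)\,dz\,db+O(r^{7/2}),\qquad \int\varphi'(z)X(rz)\,dz=O(r^{9/2}).
\]
Only bounded $b$ contribute. Let $R$ be large. For $|b|\geq Rr$ we have $|X(b)-X(0)|\gtrsim|b|^3$, while $X(rz)-X(0)=O(r^3)$. Expand $\Psi$ to first order about $X(0)-X(b)$. The constant term vanishes, the linear term contributes $O(r^{7/2})$, and the remainder contributes
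\[
O\Big(r^5\int_{|b|\geq Rr}|b|^{-3}\,db\Big)=O(r^3R^{-2}).
\]
For $b=rz'$ with $|z'|\leq R$, \eqref{eq:rescale} gives
\[
r^{-3}\big(X(rz)-X(rz')\big)\to Z:=\tfrac13\beta_0(z-z')(3\vartheta+z^2+zz'+z'^2).
\]
Near zero, $\pi\Psi(x)=x\log|x|-x$. Rescaling produces a term with a factor $\log r$, but this term is linear in $X$ and contributes $O(Rr^{9/2}|\log r|)$. After division by $r^3$, the contribution of $|b|\leq Rr$ therefore tends to
\[
\frac1\pi\int_{-R}^R\!\int\varphi'(z)(Z\log|Z|-Z)\,dz\,dz'=-\frac{\beta_0}\pi\int\varphi(z)(\vartheta+z^2)\int_{-R}^R\log|Z|\,dz'\,dz .
\]
Write $3\vartheta+z^2+zz'+z'^2=(z'+z/2)^2+\frac34(4\vartheta+z^2)$ and use $\int_\R\log(1+d^2/x^2)\,dx=2\pi|d|$. The inner integral then equals $C_R+\sqrt3\pi\sqrt{4\vartheta+z^2}+O(1/R)$, where $C_R$ does not depend on $z$. The term $C_R$ drops out because $\varphi$ annihilates quadratic polynomials. Letting $R\to\infty$, we get
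\[
r^{-3}\partial_tP_rw(0,t)\to-\sqrt3\,\beta_0\int\varphi(z)(\vartheta+z^2)\sqrt{4\vartheta+z^2}\,dz=-\sqrt3\,\beta_0\,g'(\vartheta),
\]
where
\[
g(\vartheta)=\int\varphi(z)\Big[\frac1{40}(4\vartheta+z^2)^{5/2}+\frac18z^2(4\vartheta+z^2)^{3/2}\Big]dz .
\]

\emph{Step 3: conclusion.} Since $\varphi=\chi^{(8)}$, we have $g(\infty)=0$ and
\[
g(0)=\frac3{20}\int\varphi(z)|z|^5\,dz=36\chi''(0)\neq0 .
\]
Integrate Step 2 in time. As $r\to0$ and then $L\to\infty$, the increment of $r^{-5}P_rw(0,t)$ between our two times tends to $\sqrt3\,\beta_0^2Tg(0)\neq0$. This contradicts \eqref{eq:small}.

Now let $s\geq11/2$. The set $\Sigma^s$ contains simple cusps, so part (2) of Theorem \ref{thm:main} fails. By Corollary \ref{cor:stable} in $H^5$, some smooth solution ends in a simple cusp, so part (1) fails as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sets}: construction]
Suppose that $w_*\in\mathcal W^5\cap C_c^\infty$ and that $J_*^{1/m}$ is Lipschitz for every $m\geq1$. By Lemma \ref{lem:traj}, the approximations \eqref{eq:approx} satisfy $J_i\circ\Phi_i\approx J_*+\tau+1/i$, with $\Phi_i$ uniformly bi-Lipschitz. So for every $m$ they satisfy \eqref{eq:flat} uniformly in $i$. Lemma \ref{lem:S}(1) and Proposition \ref{prop:energy} bound them in every $H^s$ on $[T-\eta,T]$. Hence the solution given by Theorem \ref{thm:main}(2) is smooth. It remains to choose $w_*$.

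Let $K$ be nonempty, compact and of upper Minkowski dimension zero. Let $G_1,G_2,\dots$ be the bounded components of $\R\setminus K$, with lengths $g_1\geq g_2\geq\cdots$. The list may be finite or empty. The left endpoints of $G_1,\dots,G_i$ are $g_i$-separated, so $g_i=O(i^{-q})$ for every $q$. Also $K$ has measure zero.

Let $a_i$ be the sum of $i'^{-2}$ over the gaps $G_{i'}$ to the left of $G_i$, and let $l$ be the same sum over all gaps. The intervals $I_i=(a_i,a_i+i^{-2})$ are disjoint subsets of $[0,l]$. Let $\theta$ be the multiple of $e^{-1/(z(1-z))}\one_{(0,1)}(z)$ with integral $1$. On $[0,l]$ define
\[
J_*(a)=\sum_ig_i\,i^2\,\theta\big(i^2(a-a_i)\big).
\]
Outside $[0,l]$ take $J_*$ smooth and positive, and equal to $e^{-1/\operatorname{dist}(a,[0,l])}$ nearby. We can do this so that $X_*(a)=\min K+\int_0^aJ_*$ equals $a$ for large $|a|$.

The decay of $g_i$ makes $J_*$ smooth and every $J_*^{1/m}$ Lipschitz. Since $K$ has measure zero, $X_*$ maps $[0,l]$ onto $[\min K,\max K]$ and $I_i$ onto $G_i$. So $X_*(\{J_*=0\})=K$. To obtain a jump, take instead $J_*=0$ on $[0,1]$ and extend it in the same way.
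\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sets}: necessity]
Let $u$ be a smooth solution that blows up at $T$, with time normalized as before and $T\leq1/2$. By Theorem \ref{thm:main}, its blowup set $K$ is nonempty and compact, and $w$ is bounded in $H^5$. So we may take $\alpha=1$ and $\gamma=1/2$.

Relabel the characteristics by their positions at time $T/2$. Then $\Xi$ is smooth for $t<T$. This change of label is $C^1$ and bi-Lipschitz. With $j_*=j(\cdot,T)$, Lemma \ref{lem:traj} and \eqref{eq:j} give
\begin{equation}\label{eq:jsmooth}
j\approx j_*+\tau,\qquad |j_t|\lesssim1,\qquad |j_{tt}|\lesssim\tau^{-1/2},\qquad K=\Xi(\{j_*=0\},T).
\end{equation}
Let $\ell(y,\tau)$ be the largest $\ell\leq1$ such that $j_*+\tau$ varies by a factor at most $\kappa$ on $B(y,\ell)$. It is $1$-Lipschitz in $y$ and nondecreasing in $\tau$. Since $\sqrt{J_*}$ is Lipschitz by Glaeser's inequality, we can fix $\kappa\geq4$ so large that $\ell\geq\tau^{1/2}$.

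\emph{Step 1: smoothness at scale $\ell$.} We claim that for every integer $n\geq2$,
\begin{equation}\label{eq:pq}
q(t):=\sup_y\ell^{n-1}|\partial_y^n\Xi|\lesssim_n1,\qquad p(t):=\sup_y\ell^{n-1}|\partial_y^n\Xi_t|\lesssim_n\tau^{-1/2}.
\end{equation}
Fix $(y_0,t)$. Put $\ell_0=\ell(y_0,\tau)$, $d=\ell_0\,j(y_0,t)$, $x_0=\Xi(y_0,t)$ and $R=1+p+q/\tau$. Define
\[
\xi(z)=\frac{\Xi(y_0+\ell_0z,t)-x_0}{d}\quad(|z|\leq\tfrac12),\qquad \tilde u(z)=\frac{u(x_0+dz,t)}{\ell_0}\quad(z\in\R).
\]
Then $\xi'\approx1$, $|(\tilde u\circ\xi)'|\lesssim1$ and $|\xi^{(n)}|+|(\tilde u\circ\xi)^{(n)}|\lesssim R$. By \eqref{eq:tame}, $|\tilde u^{(n)}|\lesssim R$ on an interval $[-c_0,c_0]$ of fixed size. On the whole line, $|\tilde u|\lesssim\tau^{-1/2}$, and $|\tilde u^{(n+1)}|\lesssim\tau^{-C_n}$ by Proposition \ref{prop:control}.

Split the Hilbert transform as in \eqref{eq:H}, at a high power of $\tau$ and at $c_0/2$, and integrate the outer part by parts $n$ times. On $[-c_0/2,c_0/2]$ this gives
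\[
|H[\tilde u]^{(n)}|\lesssim R|\log\tau|+\tau^{-1/2}.
\]
On the same interval $|H[\tilde u]'|\lesssim\tau^{-1/2}$, by \eqref{eq:ric} and \eqref{eq:jsmooth}. Since $\Xi_{tt}=H[u]\circ\Xi$, a second use of \eqref{eq:tame} gives $\ell_0^{n-1}|\partial_y^n\Xi_{tt}(y_0,t)|\lesssim\tau^{-1/2}R$. As $\ell$ is nonincreasing in $t$, we can integrate in time:
\[
p(t)\leq C+C\int_{T/2}^t\big(\tau^{-1/2}p+\tau^{-3/2}q\big)\,dt',\qquad q(t)\leq\bar q(t):=C+\int_{T/2}^tp\,dt' .
\]
The function $\bar q$ is increasing, so Gr\"onwall's inequality gives $p\lesssim\tau^{-1/2}\bar q$. Then $\bar q\,'\lesssim\tau^{-1/2}\bar q$, so $\bar q$ is bounded. This proves \eqref{eq:pq}.

\emph{Step 2: counting.} Fix a compact interval $I_0\supset\{j_*=0\}$ of length at least $1$, and let
\[
\mathcal N(\tau)=\int_{I_0}\frac{dy}{\ell(y,\tau)},\qquad d_0=\limsup_{\tau\to0}\frac{\log\mathcal N(\tau)}{|\log\tau|}\in[0,\tfrac12].
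\]
Since $\ell$ is $1$-Lipschitz, $I_0$ is covered by $O(\mathcal N(\tau))$ intervals $B(y,\ell(y,\tau)/2)$. If one of them meets $\{j_*=0\}$, then $j_*\leq\kappa\tau$ on it, so its image under $\Xi(\cdot,T)$ has length at most $\kappa\tau$. Hence the upper Minkowski dimension of $K$ is at most $d_0$.

Fix an integer $m\geq1$. By \eqref{eq:jsmooth} and \eqref{eq:pq},
\[
|j_*-(j+\tau j_t)|\lesssim\tau^{3/2},\qquad |\partial_y^m(j+\tau j_t)|\lesssim_m\ell^{-m}.
\]
Cut each covering interval into $\lceil\tau^{-2/m}\rceil$ equal pieces. By Taylor's formula, on each piece $|j_*-Q|\leq C_m\tau^{3/2}$ for a polynomial $Q$ of degree less than $m$. Let $\tau'=10C_m\tau^{3/2}$. Then $(Q+\tau')/(j_*+\tau')$ lies in $[0.9,1.1]$.

Since $Q$ has at most $m$ intervals of monotonicity, each piece splits into $O_m(|\log\tau|)$ subintervals on which $j_*+\tau'$ varies by a factor at most $4$. On each of these, $\ell(y,\tau')$ is at least $\sqrt{\tau'}$ and at least the distance from $y$ to the nearer endpoint. So each contributes $O(|\log\tau|)$ to $\mathcal N(\tau')$, and
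\[
\mathcal N(10C_m\tau^{3/2})\lesssim_m\tau^{-2/m}|\log\tau|^2\,\mathcal N(\tau).
\]
Thus $\frac32d_0\leq d_0+2/m$. Since $m$ is arbitrary, $d_0=0$.
\end{proof}

\appendix

\section{Local well-posedness and composition estimates}\label{ap:facts}
We use the following known facts, where $s>3/2$.
\begin{enumerate}[leftmargin=*]
\item The BH and Burgers equations have unique maximal $H^s$ solutions in both time directions, and these conserve the $L^2$-norm. If the data converge in $H^s$, then on any compact subinterval of the lifespan of the limit the solutions eventually exist and converge uniformly in $H^s$. This is Kato's theory \cite{Ka}, with $H$ as a bounded linear term.
\item By the commutator estimate of \cite{KP} and the skew-adjointness of $H$,
\begin{equation}\label{eq:KP}
\|u(t)\|_{H^s}\leq\|u(t_1)\|_{H^s}\exp\Big(C_s\Big|\int_{t_1}^t\|u_x\|_\infty\,dt'\Big|\Big).
\end{equation}
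So a solution continues as long as $u_x$ is bounded, and its lifespan does not depend on $s$.
\item The increasing $C^1$ diffeomorphisms $X$ of $\R$ with $X-\id\in H^s$ form a topological group for the $H^s$ topology \cite{IKT}.
\item On intervals of length $\approx1$, if $\xi'\approx1$ and $n\geq2$, then
\begin{equation}\label{eq:tame}
\begin{aligned}
\|(\xi^{-1})^{(n)}\|_\infty&\lesssim1+\|\xi^{(n)}\|_\infty,\\
\|(F\circ\xi)^{(n)}\|_\infty&\lesssim\|F^{(n)}\|_\infty+\|F'\|_\infty\big(1+\|\xi^{(n)}\|_\infty\big).
\end{aligned}
\end{equation}
These follow from the chain rule and interpolation; see \cite[Appendix A]{Ho}.
\end{enumerate}

\section{Two auxiliary lemmas}

\begin{lemma}\label{lem:approx}
In the notation of Section \ref{sec:forcing}, let $d\geq1$ be an integer with $\frac32+\epsilon<s<d+2-\epsilon$. Then
\[
\rho\,\Big\|\inf_{\deg Q\leq d}\ \sup_{B(\cdot,\rho)}|w'-Q|\Big\|_2\lesssim\rho^sc(\rho)\|w\|_c,\qquad \Big\|\sup_{B(\cdot,1)}|w'|\Big\|_2\lesssim c(1)\|w\|_c .
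\]
\end{lemma}

\begin{proof}
Let $w=\sum_rw_r$ be a Littlewood-Paley decomposition, where $w_r$ has frequencies $1/(2r)\leq|\xi|\leq2/r$ for $r<1$, and $|\xi|\leq2$ for $r=1$. Then $\|w_r\|_2\lesssim r^sc(r)\|w\|_c$. If $g$ has frequencies $O(1/r)$, the inequality
\[
\sup_{B(a,\rho)}g^2\lesssim\int_{B(a,\rho)}\big(\rho^{-1}g^2+|gg'|\big)
\]
gives $\|\sup_{B(\cdot,\rho)}|g|\|_2\lesssim(1+\rho/r)^{1/2}\|g\|_2$. Take for $Q$ the Taylor polynomial of $\sum_{r>\rho}w_r'$ at the center of the interval. The first quantity in the lemma is then
\[
\lesssim\sum_{r\leq\rho}(\rho/r)^{3/2}\|w_r\|_2+\sum_{r>\rho}(\rho/r)^{d+2}\|w_r\|_2\lesssim\rho^sc(\rho)\|w\|_c .
\]
For $\rho=1$ we have $Q=0$, which gives the second bound.
\end{proof}

The last lemma is an inequality of Bernis type \cite{Be}.

\begin{lemma}\label{lem:bernis}
If $J>0$, $\|J-1\|_{H^3}\leq M$ and $4<p<5$, then $\int|J'|^pJ^{2-p}\leq C(M,p)$.
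\end{lemma}

\begin{proof}
Define the finite quantities
\begin{align*}
I_0&=\int|J'|^pJ^{2-p}, & I_1&=\int|J'|^{p-2}J''J^{3-p},\\
I_2&=\int|J'|^{p-4}(J'')^2J^{4-p}, & I_3&=\int|J'|^{p-4}J'J'''J^{4-p}.
\end{align*}
Integrating the derivatives of $|J'|^{p-2}J'J^{3-p}$ and of $|J'|^{p-4}J'J''J^{4-p}$ gives
\[
(p-1)I_1=(p-3)I_0,\qquad -I_3=(p-3)I_2-(p-4)I_1 .
\]
By the Cauchy-Schwarz inequality, $I_1^2\leq I_0I_2$. Therefore
\[
\frac{(p-3)(5-p)}{(p-1)^2}\,I_0\leq|I_3|\leq\|J'''\|_2\,\big\||J'|^{p-3}J^{4-p}\big\|_2 .
\]
Glaeser's inequality $(J')^2\leq2\|J''\|_\infty J$ shows that $|J'|^{p-3}J^{4-p}=|J'|^{5-p}((J')^2/J)^{p-4}$ is bounded. This function is $O(|J'|)$ where $J\geq1/2$, and the set $\{J<1/2\}$ has measure at most $4M^2$. So its $L^2$-norm is at most $C(M,p)$.
\end{proof}

\end{document}
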